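\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sym}{Sym}

\begin{document}
\title{Bulk universality for sums of independent random matrices}
\author{Claude}
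\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H=A+\sum_\alpha Z_\alpha$ be an $N\times N$ real symmetric matrix, where $A$ is deterministic and the $Z_\alpha$ are independent, centered, and polynomially small in nuclear norm. We assume a bound on the total variance and a lower bound on the covariance of $H$, but no decay of correlations between the entries. If the spectral distribution of $H$ converges, we show that the local eigenvalue statistics are those of the GOE at every fixed energy where the limiting density is positive, and that the bulk eigenvectors are delocalized in every direction. This proves Wigner--Dyson--Mehta universality for contracted Wigner tensors of every order with arbitrary contracting vectors, for adjacency matrices of Erd\H{o}s--R\'enyi hypergraphs of degree at least $N^\varepsilon$, and for sample covariance matrices of $N^{1+\varepsilon}$ unconditional log-concave vectors. The proof expands the resolvent in the independent summands instead of the dependent entries, and it uses no self-consistent equation for $H$.
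\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

Wigner, Dyson, and Mehta predicted that the spacings between the eigenvalues of a large random matrix depend on little more than its symmetry type \cite{Meh04}. For matrices with independent entries, this is now a theorem \cite{ESY11,TV11,EY17}. It has been extended to sparse matrices \cite{HLY15} and to matrices whose entries have rapidly decaying correlations \cite{Che17,AEK19,EKS19}.

Many matrices of current interest have correlations of a different kind. They are computed from a larger collection of independent variables, each of which affects entries in several rows. Contractions of random tensors are a basic example.

\begin{definition}[Contracted Wigner tensor]\label{defn:tensor}
Fix $d\geq3$. Following \cite{AG23}, a \emph{Wigner tensor} is a random symmetric array $(\mathbf{T}(k))_{k\in[N]^d}$ whose entries are independent up to symmetry and have uniformly bounded moments of every order. An entry with at least two distinct indices is centered. An entry with at least three distinct indices has variance $1/n_k$, where $n_k$ is the number of distinct rearrangements of $k$. For unit vectors $u_1,\ldots,u_{d-2}\in\R^N$, let $U=\sym(u_1\otimes\cdots\otimes u_{d-2})$ be their symmetrized product. The normalized \emph{contraction} is the matrix
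\begin{equation}\label{eq:contraction}
H(i,j)=\frac{\sqrt{d(d-1)}}{\sqrt N\,\norm{U}_2}\sum_{l\in[N]^{d-2}}\mathbf{T}(i,j,l)U(l).
\end{equation}
\end{definition}

Au and Garza-Vargas \cite{AG23} proved that the spectral distribution of \eqref{eq:contraction} converges to the semicircle law for every choice of contracting vectors, extending a result for Gaussian tensors of order three \cite{GCC22}. Their key idea is to bypass the dependent entries of $H$. They expand in the independent entries of $\mathbf{T}$, record which entries coincide by a graph, and remove the contracting vectors with the Cauchy--Schwarz inequality. Their results concern the global distribution of the eigenvalues. We take up the questions of
\begin{enumerate}[label=(Q\arabic*)]
\item\label{q:local} the statistics of \eqref{eq:contraction} on the scale of individual eigenvalues;
\item\label{q:vectors} the delocalization of its eigenvectors;
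\item\label{q:general} the same two problems for a general sum of independent random matrices, where no structure is imposed on the correlations.
\end{enumerate}
At large scales, the spectrum in \ref{q:general} is described by the universality principle of Brailovskaya and van Handel \cite{BvH24}. That principle does not reach the eigenvalue spacing, and the existing local theory does not cover even \ref{q:local}; see Section \ref{sec:existing}. We treat all three questions in the following setting.

\begin{definition}[Diffuse sum]\label{defn:diffuse}
Fix $c,\kappa\in(0,1)$. Let
\[
H=A+\sum_\alpha Z_\alpha,\qquad Z_\alpha=\sum_{s\leq 2N}\lambda_{\alpha,s}\,e_{\alpha,s}e_{\alpha,s}^{\mathsf T},
\]
where $A$ is a deterministic real symmetric $N\times N$ matrix with $\norm{A}\leq N^{1/c}$, and $\alpha$ ranges over a finite set of any size. The $\lambda_{\alpha,s}$ are real, and the $e_{\alpha,s}\in\R^N$ are unit vectors that need not be orthogonal. The families $(\lambda_{\alpha,s},e_{\alpha,s})_s$ are independent for different $\alpha$, and $\E Z_\alpha=0$. For $T\in\C^{N\times N}$, put
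\[
\ell_T(Z_\alpha)=\sum_s|\lambda_{\alpha,s}|\,\norm{Te_{\alpha,s}}_2.
\]
We call $H$ a \emph{diffuse sum} if the following hold for all large $N$.
\begin{enumerate}[label=(\roman*)]
\item\label{cond:small} (Small summands) There are numbers $R$ and $v$, with $1\leq v\leq N^{1-c}$ and $Rv\leq N^{-c}$, such that
\[
\ell_I(Z_\alpha)\leq R\ \text{ a.s. for all }\alpha,\qquad \sum_\alpha\E\big[\ell_T(Z_\alpha)^2\big]\leq v\norm{T}_2^2\ \text{ for all }T.
\]
\item\label{cond:nondeg} (Nondegeneracy) For every real symmetric $B$,
\[
\Var\Tr(HB)\geq\frac{2\kappa}{N}\norm{B}_2^2-\frac{1}{\kappa N}\sum_iB(i,i)^2.
\]
\end{enumerate}
\end{definition}

\begin{example}[Summands of low rank]\label{eg:rank}
If we use the spectral decomposition of $Z_\alpha$, then $\ell_I$ is the nuclear norm. If moreover every $Z_\alpha$ has rank at most $\varrho$, then $\ell_T(Z_\alpha)^2\leq\varrho\norm{TZ_\alpha}_2^2$, so we may take
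\[
R=\varrho\max_\alpha\operatorname{ess\,sup}\norm{Z_\alpha},\qquad v=\max\big(1,\varrho\norm{\E(H-\E H)^2}\big).
\]
When the rank and the matrix variance are bounded, \ref{cond:small} therefore asks only that $\norm{Z_\alpha}\leq N^{-\varepsilon}$ for some $\varepsilon>0$.
\end{example}

Write $\lambda_1,\ldots,\lambda_N$ for the eigenvalues of $H$ and $\psi_1,\ldots,\psi_N$ for orthonormal eigenvectors. For a test function $F\in C_c^\infty(\R^k)$, an energy $E$, and a density $\gamma>0$, define
\[
S_F(H;E,\gamma)=\sum_{i_1,\ldots,i_k\text{ distinct}}F\big(N\gamma(\lambda_{i_1}-E),\ldots,N\gamma(\lambda_{i_k}-E)\big).
\]
Let $p_k$ be the $k$-point correlation function of the bulk limit of the Gaussian orthogonal ensemble (GOE), normalized to unit density. Our main result says that a global law is all one needs to determine the local statistics.

\begin{theorem}\label{thm:main}
Let $H$ be a diffuse sum whose expected spectral distribution converges weakly to a probability measure $\rho$. Then $\rho$ has a bounded continuous density, which we also denote by $\rho$. For every $E$ with $\rho(E)>0$, every $k$, and every $F\in C_c^\infty(\R^k)$,
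\[
\lim_{N\to\infty}\E\,S_F(H;E,\rho(E))=\int_{\R^k}F(x)p_k(x)\,dx.
\]
\end{theorem}

The proof rests on a local law, which also answers \ref{q:vectors}. We write $m_\rho$ for the Stieltjes transform of $\rho$, and $m_H$ for that of the spectral distribution of $H$.

\begin{theorem}\label{thm:local}
In the setting of Theorem \ref{thm:main}, let $\mathcal I\subset\{\rho>0\}$ be compact and let $\varepsilon,D>0$. For all large $N$ and every deterministic unit vector $u$, with probability at least $1-N^{-D}$,
\[
\sup_{E\in\mathcal I,\ N^{-1+\varepsilon}\leq\eta\leq1}|m_H(E+i\eta)-m_\rho(E+i\eta)|\leq\varepsilon
\qquad\text{and}\qquad
\max_{i:\lambda_i\in\mathcal I}\langle u,\psi_i\rangle^2\leq N^{-1+\varepsilon}.
\]
\end{theorem}

\begin{remark}[Scope]
Condition \ref{cond:nondeg} cannot be dropped. The direct sum of two independent Wigner matrices with bounded entries satisfies \ref{cond:small}, and its local limit is a superposition of two independent processes. The second term in \ref{cond:nondeg} allows the diagonal to vanish. We make no claims about the spectral edge.
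\end{remark}

As in \cite{AG23}, we work with the underlying independent variables rather than the entries of $H$. We compare $H$ with a Gaussian matrix one summand at a time. The error is a sum of graphs in which one summand occurs three times. Two of the occurrences are summed over $\alpha$ by the Cauchy--Schwarz inequality and the Ward identity, whatever the directions $e_{\alpha,s}$ may be, and the third contributes the small factor $R$. At spectral resolution $\eta$, this lets us replace a fraction of the summands slightly larger than $\eta$ by Gaussians. Condition \ref{cond:nondeg} extracts a GOE matrix from these Gaussians, and a GOE component of that size improves the resolution. Iterating the two steps brings us to $\eta=N^{-1+\varepsilon}$.

The alternation of a Gaussian flow with a comparison step is the zigzag strategy of Cipolloni, Erd\H{o}s, and Schr\"oder \cite{CES24}, which was applied to correlated matrices in \cite{EHR25}. We also borrow self-consistent comparison from \cite{KY17}, random characteristics from \cite{vSW19}, and the passage from a local law to universality from \cite{ESY11,LSY19}. What is new here is a comparison estimate that needs no information about the correlations (Lemma \ref{lem:comparison}), together with an iteration that needs no equation for the limit. Section \ref{sec:background} collects the tools. Section \ref{sec:main} proves the main results, assuming two lemmas that are proved in Section \ref{sec:technical}.

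\subsubsection*{Notation}
We write $\norm{\cdot}$ for the operator norm and $\norm{\cdot}_2$ for the Euclidean norm of a vector, matrix, or tensor. For a real symmetric $K$, put $G_K(z)=(K-z)^{-1}$ and $m_K=N^{-1}\Tr G_K$. The letter $W$ denotes a GOE matrix with $\Var\Tr(WB)=2\norm{B}_2^2/N$. An event holds \emph{with overwhelming probability} if it fails with probability $O_D(N^{-D})$ for every $D$. We write $X\prec Y$ if, for every $\varepsilon>0$, $|X|\leq N^\varepsilon Y$ with overwhelming probability. Such bounds are uniform in the spectral parameter, the interpolation parameters, and the deterministic unit vector $u$. Resolvents are polynomially Lipschitz in $z$, so a union bound over a net makes them simultaneous in $z$ on the domains we use. Constants $C$ do not depend on $N$.

\subsection{Applications}\label{sec:applications}
Say that $H$ is \emph{universal} if the conclusions of Theorems \ref{thm:main} and \ref{thm:local} hold with $\rho$ the semicircle law on $[-2,2]$.

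\begin{corollary}[Contracted tensors]\label{cor:tensor}
Let $\mathbf{T}$ be a Wigner tensor of order $d\geq3$ whose entries all have variance bounded away from zero. Then the contraction \eqref{eq:contraction} is universal for every sequence of deterministic contracting vectors.
\end{corollary}

\begin{corollary}[Hypergraphs]\label{cor:hypergraph}
Fix $r\geq3$ and $\varepsilon>0$. Make each $r$-subset of $[N]$ an edge independently with probability $p$, where $\binom{N-1}{r-1}p(1-p)\geq N^\varepsilon$. Let $\mathsf A(i,j)$ be the number of edges containing $i$ and $j$ for $i\neq j$, and let $\mathsf A(i,i)=0$. With $c_2=\binom{N-2}{r-2}$, the matrix
\[
H=\frac{\mathsf A+c_2pI}{\sqrt{Nc_2p(1-p)}}
\]
is universal.
\end{corollary}

\begin{corollary}[Sample covariance matrices]\label{cor:covariance}
Let $x\in\R^N$ be a random vector with $\E xx^{\mathsf T}=I$ whose law is invariant under sign changes of the coordinates. Suppose that the coordinates have uniformly bounded moments of every order, that $\E[x(i)^2x(j)^2]$ is bounded away from zero, and that $\norm{x}_2^2/N\to1$ in probability. If $x_1,\ldots,x_M$ are independent copies of $x$ and $N^{1+\varepsilon}\leq M\leq N^{1/\varepsilon}$ for some $\varepsilon>0$, then $H=(MN)^{-1/2}\sum_\alpha(x_\alpha x_\alpha^{\mathsf T}-I)$ is universal.
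\end{corollary}

The hypotheses of Corollary \ref{cor:covariance} hold for every isotropic unconditional log-concave vector. Indeed, its coordinates have exponential tails and densities bounded by one, and its norm concentrates \cite{Kla07}.

\subsection{Comparison with existing results}\label{sec:existing}
The most general local results for correlated matrices that we know of \cite{EKS19,EHR25} require each normalized entry to be almost independent, up to a high power of $N^{-1}$, of the entries outside a neighborhood of size less than $N^{1/2}$. They allow laws that are not sums of independent matrices, so they are not contained in our theorem. However, they do not apply to our examples. Take $d=3$ and a constant contracting vector in \eqref{eq:contraction}. Then $\sqrt NH(i,j)$ has covariance of order $N^{-1}$ with every other off-diagonal entry in its row. The same happens in Corollary \ref{cor:hypergraph}, where the entries may also be sparse.

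The results of \cite{BvH24} apply to sums of independent matrices without a rank or nondegeneracy condition. Their resolvent estimates require $\im z$ to exceed a small power of the size of the summands, which in our examples is far above $N^{-1}$.

For contracted tensors, outliers in the Gaussian case are studied in \cite{MT24}, and heavy-tailed tensors in \cite{BI26}. For hypergraphs, global laws and results on extreme eigenvalues appear in \cite{LP12,MPT24,ABB26}. To our knowledge, bulk universality was open for the models in all three corollaries, apart from special cases such as Gaussian tensors or matrices built from independent entries. The analogue of Corollary \ref{cor:hypergraph} for graphs is due to \cite{HLY15}.

\section{Background}\label{sec:background}

\subsection{Graphs of resolvents}\label{sec:graphs}
Let $G=G_K(z)$ and $\eta=\im z>0$. The matrix $G$ is complex symmetric and satisfies the Ward identity $GG^*=\eta^{-1}\im G$. For a real unit vector $u$ and $\eta\leq\eta'$, we have
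\begin{equation}\label{eq:monotone}
|u^{\mathsf T}G_K(E+i\eta)u|\leq\frac{2\eta'}{\eta}\,|u^{\mathsf T}G_K(E+i\eta')u|.
\end{equation}
Indeed, $\eta\im u^{\mathsf T}Gu$ increases with $\eta$, and $|\partial_\eta u^{\mathsf T}Gu|\leq\eta^{-1}\im u^{\mathsf T}Gu$.

Our observables have the form $g(K)=\Tr(QG)$, where $Q$ is real, positive semidefinite, and of trace one. The choices $Q=uu^{\mathsf T}$ and $Q=I/N$ give $u^{\mathsf T}Gu$ and $m_K$. A derivative of $g$ in directions $X_1,\ldots,X_j$ is a signed sum of $j!$ terms of the form
\[
\Tr(QGX_1G\cdots GX_jG).
\]
As in \cite{AG23}, we picture such a term as a cycle. It has a diamond for each $X_l$ and a box for $Q$, joined by resolvent edges. Write each $X_l$ as $\sum_s\lambda_se_se_s^{\mathsf T}$. An edge between two diamonds then becomes a scalar $e^{\mathsf T}Ge'$. The two edges at the box become the vectors $Q^{1/2}Ge$ and $Q^{1/2}Ge'$, which we separate by the Cauchy--Schwarz inequality. The weight of a diamond next to the box is thus
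\[
\ell(X;K):=\ell_{Q^{1/2}G_K(z)}(X).
\]

\begin{lemma}[Weights of a cycle]\label{lem:cycle}
Let $X,X'$ be decomposed as in Definition \ref{defn:diffuse}, with $\ell_I(X),\ell_I(X')\leq R$. Let $\Lambda\geq1$ satisfy $\Lambda R\leq1/8$, and suppose that
\[
|e^{\mathsf T}Ge'|\leq\Lambda,\qquad\norm{Q^{1/2}Ge}_2\leq\Lambda
\]
for all vectors $e,e'$ in the two decompositions. Put $L=\ell(X;K)+\ell(X';K)$, so that $L\leq2\Lambda R$. For $\tilde K=K+sX+s'X'$ with $s,s'\in[0,1]$,
\begin{equation}\label{eq:weights}
|\ell(X;\tilde K)-\ell(X;K)|\leq L/4,\qquad|\ell(X';\tilde K)-\ell(X';K)|\leq L/4.
\end{equation}
Moreover, the derivatives of $g$ at $\tilde K$, in any directions from $\{X,X'\}$, satisfy
\begin{equation}\label{eq:derivatives}
|\partial g|\leq C\Lambda L,\qquad|\partial^2g|\leq C\Lambda L^2,\qquad|\partial^3g|\leq C\Lambda^2RL^2.
\end{equation}
\end{lemma}

\begin{proof}
The resolvent $\tilde G$ of $\tilde K$ satisfies $\tilde G=G-G(sX+s'X')\tilde G$. Hence $\tilde\Lambda=\max_{e,e'}|e^{\mathsf T}\tilde Ge'|$ obeys $\tilde\Lambda\leq\Lambda+2\Lambda R\tilde\Lambda$, and so $\tilde\Lambda\leq2\Lambda$. The same identity gives
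\[
\norm{Q^{1/2}(\tilde G-G)e}_2\leq2\Lambda L\leq\Lambda.
\]
Summing the first inequality against the weights $|\lambda_s|$ proves \eqref{eq:weights}. In particular, both weights at $\tilde K$ are at most $2L$.

A cycle with $j\geq2$ diamonds has two diamonds next to the box, $j-2$ other diamonds, and $j-1$ scalar edges. It is therefore bounded by $(2L)^2R^{j-2}(2\Lambda)^{j-1}$. For $j=1$, the bound is $\sum_s|\lambda_s|\norm{Q^{1/2}\tilde Ge_s}_2^2\leq4\Lambda L$.
\end{proof}

\subsection{Free convolution and Dyson Brownian motion}\label{sec:dbm}
Let $V$ be a real symmetric matrix and $b>0$. The free convolution of its spectral distribution with the semicircle law of variance $b$ has a continuous density $\rho_{V,b}$. Its Stieltjes transform $m$ extends continuously to $\R$ and satisfies $m(z)=m_V(z+bm(z))$ \cite{Bia97}. We need the following form of the regularity established in \cite{Bia97}.

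\begin{lemma}\label{lem:holder}
For $l=1,2$, let $\im w_l>0$, $m_l=m_V(w_l)$, and $\zeta_l=w_l-bm_l$. If $\im\zeta_1,\im\zeta_2>0$, then
\[
|m_l|^2\leq b^{-1},\qquad|m_1-m_2|^3\leq2b^{-2}|\zeta_1-\zeta_2|.
\]
\end{lemma}

\begin{proof}
Put $h_l(x)=(x-w_l)^{-1}$, and let $\int$ denote integration against the spectral distribution of $V$. Since $\im\zeta_l>0$, we have $b\int|h_l|^2=b\im m_l/\im w_l\leq1$, which proves the first bound. With $J=\int h_1h_2$, we get $|J|\leq1/b$ and
\[
\re(1-bJ)\geq\frac b2\int|h_1-\bar h_2|^2\geq\frac b2|m_1-\bar m_2|^2\geq\frac b2|m_1-m_2|^2.
\]
Now use $m_1-m_2=(w_1-w_2)J$ and $\zeta_1-\zeta_2=(w_1-w_2)(1-bJ)$.
\end{proof}

The only deep input that we use for Theorem \ref{thm:main} is the following result of Landon, Sosoe, and Yau.

\begin{theorem}[{\cite[Theorem 2.2]{LSY19}}]\label{thm:lsy}
Fix $\sigma>0$, $C\geq1$, and $E\in\R$. Let $\eta_*,\omega,b$ depend on $N$ and satisfy
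\[
\eta_*\geq N^{-1+\sigma},\qquad\omega\leq N^{-\sigma},\qquad N^\sigma\eta_*\leq b\leq N^{-\sigma}\omega^2.
\]
Let $V$ be a deterministic real symmetric matrix with $\norm{V}\leq N^C$ and
\[
C^{-1}\leq\im m_V(x+i\eta)\leq C\qquad\text{for }|x-E|\leq\omega,\ \eta_*\leq\eta\leq10.
\]
Then $\E\,S_F(V+\sqrt bW;E,\rho_{V,b}(E))\to\int Fp_k$ for every $k$ and every $F\in C_c^\infty(\R^k)$.
\end{theorem}

The result is stated in \cite{LSY19} for diagonal $V$ and for energies near $0$. The form above follows by a shift and the orthogonal invariance of $W$. Since it holds for every sequence of admissible $V$, it holds uniformly over them.

\section{Proofs of the main results}\label{sec:main}

\subsection{Setup and complications}\label{sec:setup}
Let $Z^{\mathrm g}$ be the centered Gaussian matrix with the same covariance as $H$. Let $\Delta$ be an independent diagonal matrix with i.i.d.\ $\mathcal N(0,1/(\kappa N))$ entries, and put $Y=Z^{\mathrm g}+\Delta$. By \ref{cond:nondeg}, the covariance of $Y$ dominates that of $\sqrt\kappa W$. Hence
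\[
Y\stackrel{\mathrm d}{=}Y^\flat+\sqrt\kappa\,W
\]
for a centered Gaussian matrix $Y^\flat$ independent of $W$. For $a\in[0,1/2]$ and $\theta\in[0,1-a]$, define
\[
K_a(\theta)=A+\sqrt a\,Y^\flat+\sum_\alpha\chi_\alpha Z_\alpha+\sqrt{1-a-\theta}\,Y,\qquad V_a=K_a(1-a).
\]
Here the $\chi_\alpha$ are Bernoulli variables with mean $\theta$, and all the ingredients are independent. Then $V_0=H$, and
\begin{equation}\label{eq:splitting}
K_a(1-a-t)\stackrel{\mathrm d}{=}V_{a+t}+\sqrt{\kappa t}\,W,\qquad K_a(0)\stackrel{\mathrm d}{=}A+Y^\flat+\sqrt{\kappa(1-a)}\,W.
\end{equation}

There are two complications. First, the error in comparing $K_a(\theta)$ at two values of $\theta$ grows like $1/\eta$, so at small scales we can vary $\theta$ only over a short interval. Second, the directions $e_{\alpha,s}$ may be random, so bounds on the resolvent in deterministic directions apply only after $Z_\alpha$ has been deleted. This is why we interpolate by deleting summands rather than by rescaling them.

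The first technical lemma controls the dependence on $\theta$.

\begin{lemma}[Comparison]\label{lem:comparison}
Fix $k$. Let $z_1,\ldots,z_k$ have common imaginary part $\eta\geq N^{-2}$, let $Q$ be as in Section \ref{sec:graphs}, and put $g(K)=(\Tr QG_K(z_l))_{l\leq k}$. Let $\varphi:\C^k\to\R$ be smooth as a function of $2k$ real variables. Assume that $\varphi$ and its first three derivatives are bounded by $N^C$ when $\max_l|x_l|\leq N^2+1$, and put
\[
\Phi(x)=\sup\big\{|\nabla^j\varphi(y)|:1\leq j\leq3,\ |y-x|\leq N^{-c/2}\big\}.
\]
Suppose that $1\leq\Lambda\leq N^{c/5}$, and that $u^{\mathsf T}G_{K_a(\theta)}(z_l)u\prec\Lambda$ for all $l$ and all $\theta$ in an interval $\Theta$. Then, for any $\varepsilon,D>0$, all large $N$, and all $\theta_0\leq\theta_1$ in $\Theta$,
\[
\big|\E\varphi(g(K_a(\theta_1)))-\E\varphi(g(K_a(\theta_0)))\big|\leq\frac{N^{\varepsilon-c}\Lambda^5}{\eta}\int_{\theta_0}^{\theta_1}\E\Phi(g(K_a(\theta)))\,d\theta+N^{-D}.
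\]
\end{lemma}

The second describes the effect of adding a GOE component. It is a version of the estimates in \cite{vSW19} that holds for an arbitrary initial matrix.

\begin{lemma}[Gaussian flow]\label{lem:flow}
Fix $\delta,\kappa_0\in(0,1)$. Let $V$ be a deterministic real symmetric matrix and $u$ a unit vector. Let $B_t$ be the symmetric matrix Brownian motion with $B_t\stackrel{\mathrm d}{=}\sqrt tW$. There are random continuous maps $w_t$ of the upper half-plane into itself with the following properties. With overwhelming probability, uniformly in $V$ and $u$, for all $t\in[0,1]$ and all $z$ with $|z|\leq N$ and $\eta=\im z\geq N^{-1+\delta}$, the point $w=w_t(z)$ satisfies:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\im w\geq\eta$ and $|w-z|\leq t/\eta$;
\item $|m_{V+B_t}(z)-m_V(w)|\leq\dfrac{N^{\delta/2}}{N\eta}$ and $|z-w+tm_V(w)|\leq t\,\dfrac{N^{\delta/2}}{N\eta}$;
\item if $\im m_V(w)\geq\kappa_0$, then $|u^{\mathsf T}G_{V+B_t}(z)u|\leq3\big(1+|u^{\mathsf T}G_V(w)u|\big)$.
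\end{enumerate}
\end{lemma}

Both lemmas are proved in Section \ref{sec:technical}. From now on, $\delta=1/n$ for a fixed integer $n\geq100/c$. We will mostly use Lemma \ref{lem:comparison} through the following consequence.

\begin{lemma}\label{lem:transfer}
Let $\Theta=[\theta_0,\theta_1]$ and $\im z\geq N^{-1}$, with $\theta_1-\theta_0\leq N^{4\delta}\im z$. Suppose that $u^{\mathsf T}G_{K_a(\theta)}(z)u\prec N^{5\delta}$ for $\theta\in\Theta$. Let $x_0\in\C$ be deterministic and bounded. If either of the estimates
\[
u^{\mathsf T}G_{K_a(\theta)}(z)u\prec N^{4\delta},\qquad m_{K_a(\theta)}(z)-x_0\prec N^{-\delta/3}
\]
holds at $\theta=\theta_0$, then it holds for all $\theta\in\Theta$.
\end{lemma}

\begin{proof}
Fix an integer $q$. For the first estimate, take $Q=uu^{\mathsf T}$ and $\varphi(x)=(1+N^{-8\delta}|x|^2)^q$. For the second, take $Q=I/N$ and $\varphi(x)=(1+N^{2\delta/3}|x-x_0|^2)^q$. In both cases $\Phi\leq C_qN^\delta\varphi$. We apply Lemma \ref{lem:comparison} with $\Lambda=N^{5\delta}$ and $\varepsilon=\delta$. Since $C_qN^{31\delta-c}\leq1$ for large $N$, Gr\"onwall's inequality gives
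\[
\E\varphi(g(K_a(\theta)))\leq3\,\E\varphi(g(K_a(\theta_0)))+1\qquad(\theta\in\Theta).
\]
The hypothesis at $\theta_0$ and the bound $\norm{G}\leq N$ show that the right side is $O(N^{\varepsilon'})$ for every $\varepsilon'>0$. As $q$ is arbitrary, Markov's inequality completes the proof.
\end{proof}

\subsection{The global scale}\label{sec:global}
For $b\in[\kappa/2,\kappa]$, put
\[
P_b=A+Y^\flat+\sqrt b\,W,\qquad\mu_b(z)=\E m_{P_b}(z),\qquad\mathcal S=\{z:|z|\leq N,\ \im z\geq N^{-4\delta}\}.
\]
The next proposition does not assume that the spectral distribution converges.

\begin{proposition}\label{prop:global}
For $z,z'\in\mathcal S$ and $b,b'\in[\kappa/2,\kappa]$,
\begin{equation}\label{eq:holder}
|\mu_b(z)|\leq C,\qquad|\mu_b(z)-\mu_{b'}(z')|\leq C\big(|z-z'|+|b-b'|+N^{-1/2}\big)^{1/3}.
\end{equation}
Moreover, for $a\in[0,1/2]$ and $z\in\mathcal S$,
\begin{equation}\label{eq:global}
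m_{V_a}(z)-\mu_{\kappa(1-a)}(z)\prec N^{-\delta/3}.
\end{equation}
\end{proposition}

\begin{proof}
Assume that $b\leq b'$. Condition on $V=A+Y^\flat$, apply Lemma \ref{lem:flow}, and put $w_1=w_b(z)$ and $w_2=w_{b'}(z')$. On $\mathcal S$, the errors in (b) are at most $N^{-1/2}$, which is less than $\im z$ and $\im z'$. So $w_1-bm_V(w_1)$ and $w_2-b'm_V(w_2)$ lie in the upper half-plane, within $N^{-1/2}$ of $z$ and $z'$ respectively. By Lemma \ref{lem:holder}, both values $m_V(w_l)$ are bounded. The point $w_2-bm_V(w_2)$ is then also in the upper half-plane, within $C|b-b'|+N^{-1/2}$ of $z'$. Lemma \ref{lem:holder} and (b) now give the bounds \eqref{eq:holder} for $m_{V+B_b}(z)$ and $m_{V+B_{b'}}(z')$, with overwhelming probability. Taking expectations proves \eqref{eq:holder}.

For real symmetric $B$, we have $|\Tr Z_\alpha B|\leq\ell_I(Z_\alpha)\norm{B}$. Condition \ref{cond:small} with $T=I$ yields
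\[
\Var\Tr(P_bB)\leq\Var\Tr(YB)\leq(Nv+\kappa^{-1})\norm{B}^2.
\]
The gradient of $K\mapsto m_K(z)$ is $-G^2/N$, which has norm at most $N^{-1+8\delta}$ on $\mathcal S$. As a function of standard Gaussian variables, $m_{P_b}(z)$ is therefore Lipschitz with constant $CN^{-c/2+8\delta}$. Gaussian concentration gives $m_{P_b}(z)-\mu_b(z)\prec N^{-\delta/3}$. By \eqref{eq:splitting}, $K_a(0)$ has the law of $P_{\kappa(1-a)}$. Lemma \ref{lem:transfer} applies on $\Theta=[0,1-a]$ because $\norm{G}\leq N^{4\delta}$ on $\mathcal S$, and it proves \eqref{eq:global}.
\end{proof}

\begin{remark}[The Gaussian model]\label{rem:gaussian}
We have $P_\kappa\stackrel{\mathrm d}{=}A+Z^{\mathrm g}+\Delta$ and $\norm{\Delta}\prec N^{-1/2}$. So \eqref{eq:global} with $a=0$ shows that the expected spectral distributions of $H$ and $A+Z^{\mathrm g}$ have the same weak limits.
\end{remark}

Assume from now on that the expected spectral distribution of $H$ converges to $\rho$. By \eqref{eq:global}, $\mu_\kappa\to m_\rho$ pointwise on the upper half-plane. By \eqref{eq:holder}, $m_\rho$ is bounded and H\"older continuous there. It therefore extends continuously to $\R$, and $\rho$ has the bounded continuous density $\pi^{-1}\im m_\rho$. The equicontinuity in \eqref{eq:holder} also gives, for each fixed $C$,
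\begin{equation}\label{eq:uniform}
\sup_{z\in\mathcal S,\ |z|\leq C}|\mu_\kappa(z)-m_\rho(z)|\to0.
\end{equation}

\subsection{Descent to the local scale}\label{sec:descent}
Fix a compact set $\mathcal I\subset\{\rho>0\}$ and an energy $E\in\mathcal I$. All estimates below are uniform in $E$. Put
\[
m_*=\mu_\kappa(E+iN^{-4\delta}).
\]
By \eqref{eq:uniform}, $m_*=m_\rho(E)+o(1)$. Hence $|m_*|\leq C$ and $\im m_*\geq2\kappa_0$ for a constant $\kappa_0\in(0,1)$. For $4\leq j\leq n-1$, define
\[
\eta_j=N^{-j\delta},\qquad t_j=N^{2\delta}\eta_j,\qquad a_j=\sum_{l=j+1}^{n-1}t_l,\qquad\omega_j=(2-j\delta)N^{-\delta},
\]
and
\[
\cD_j=\{z:|\re z-E|\leq\omega_j,\ \eta_j\leq\im z\leq\omega_j\}.
\]
Note that $a_{j-1}=a_j+t_j$, that $a_4\leq2N^{-3\delta}$, and that $a_{n-1}=0$. We call a random matrix $K$ \emph{$j$-regular} if
\[
u^{\mathsf T}G_K(z)u\prec N^{4\delta}\qquad\text{and}\qquad m_K(z)-m_*\prec N^{-\delta/3}\qquad\text{for }z\in\cD_j.
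\]

\begin{proposition}\label{prop:descent}
The matrix $V_{a_j}$ is $j$-regular for $4\leq j\leq n-1$. If $j\geq5$, then $K_{a_j}(\theta)$ is $j$-regular uniformly for $\theta\in\Theta_j:=[1-a_j-t_j,1-a_j]$.
\end{proposition}

\begin{proof}
For $j=4$, the first estimate is trivial and the second follows from Proposition \ref{prop:global}. Let $j\geq5$, and assume that $V=V_{a_{j-1}}$ is $(j-1)$-regular. Put $b=\kappa t_j$, so that $b\leq N^{-3\delta}$.

\subsubsection*{Step 1: Adding the GOE component}
Condition on $V$ and apply Lemma \ref{lem:flow}. With overwhelming probability, its conclusions hold and $|m_V-m_*|\leq N^{-\delta/4}$ throughout $\cD_{j-1}$. We claim that on this event $w_b(\cD_j)\subset\cD_{j-1}$.

Let $z$ move down a vertical segment of $\cD_j$, starting from height $\omega_j$, and put $w=w_b(z)$. At the start, (a) gives $|w-z|\leq N^{-2\delta}$. Since $\omega_{j-1}-\omega_j=\delta N^{-\delta}$, we have $w\in\cD_{j-1}$ there. Whenever $w\in\cD_{j-1}$, (b) gives $w=z+b(m_*+o(1))$, and hence
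\[
|w-z|\leq CN^{-3\delta},\qquad\im w\geq\kappa_0b=\kappa_0\kappa N^\delta\eta_{j-1}>\eta_{j-1}.
\]
Thus $w$ lies in the interior of $\cD_{j-1}$ whenever it lies in $\cD_{j-1}$. The claim follows by continuity.

Parts (b) and (c) now show that $V+\sqrt bW$ is $j$-regular. By \eqref{eq:splitting}, this matrix has the law of $K_{a_j}(\theta)$ at the left endpoint of $\Theta_j$.

\subsubsection*{Step 2: Restoring the summands}
We prove the two estimates for all $\theta\in\Theta_j$ and all $z\in\cD_j$ with $\im z\geq\eta_l$, by induction on $l=4,\ldots,j$. The length condition of Lemma \ref{lem:transfer} holds because $t_j\leq N^{2\delta}\im z$ on $\cD_j$. It remains to check its hypothesis $u^{\mathsf T}Gu\prec N^{5\delta}$. For $l=4$, this follows from $\norm{G}\leq N^{4\delta}$. For $l>4$ and $\eta_l\leq\im z\leq\eta_{l-1}$, it follows from \eqref{eq:monotone} and the bound already proved at $\re z+i\eta_{l-1}$. Lemma \ref{lem:transfer} and Step 1 then give both estimates. The right endpoint of $\Theta_j$ corresponds to $V_{a_j}$.
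\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Choose $\delta<\varepsilon/10$. By Proposition \ref{prop:descent}, $H=V_0$ is $(n-1)$-regular, and $\eta_{n-1}=N^{-1+\delta}$. This gives the first bound for $\eta\leq N^{-\delta}$, because $m_*-m_\rho(E+i\eta)\to0$ uniformly in that range. For larger $\eta$, use \eqref{eq:global} and \eqref{eq:uniform}. For the eigenvectors, take $\eta=\eta_{n-1}$ and note that
\[
\max_{i:\lambda_i\in\mathcal I}\langle u,\psi_i\rangle^2\leq\eta\sup_{E\in\mathcal I}\im u^{\mathsf T}G_H(E+i\eta)u\prec N^{-1+5\delta}.\qedhere
\]
\end{proof}

\subsection{Correlation functions}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $k$ and choose $\delta\leq c/(100k^2)$. Put $t=t_{n-1}=N^{-1+3\delta}$, $b=\kappa t$, and $V=V_t=V_{a_{n-2}}$. We first treat $K_0(1-t)\stackrel{\mathrm d}{=}V+\sqrt bW$, and then compare it with $H=K_0(1)$.

\subsubsection*{Step 1: The matrix with a GOE component}
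We check the hypotheses of Theorem \ref{thm:lsy} with $\eta_*=\eta_{n-2}=N^{-1+2\delta}$, $\omega=N^{-\delta}$, and $\sigma=\delta/2$. The bounds on $\im m_V$ hold with overwhelming probability. For $\eta\leq N^{-\delta}$, they follow from Proposition \ref{prop:descent}. For larger $\eta$, they follow from Proposition \ref{prop:global} and \eqref{eq:uniform}, since $\im m_\rho(x+i\eta)$ is continuous and positive for $x$ near $E$ and $0\leq\eta\leq10$. Also $\E\norm{V-A}_2^2\leq Nv+C$, so $\norm{V}\leq N^C$ outside an event of probability $N^{-k-1}$. The exceptional events are negligible because $|S_F|\leq CN^k$.

To identify the density, let $m$ be the Stieltjes transform of $\rho_{V,b}$, and put $w=z+bm(z)$ with $z=E+i\eta$. The continuity argument in Step 1 of Proposition \ref{prop:descent} applies to this $w$ for all $0<\eta\leq\omega_{n-1}$, since $|m(z)|\leq1/\eta$ and $w=z+bm_V(w)$ exactly. It gives $w\in\cD_{n-2}$, so $m(z)=m_*+o(1)$. Letting $\eta\downarrow0$, we obtain $\rho_{V,b}(E)=\rho(E)+o(1)$. A dilation by $1+o(1)$ does not change the vague limit of a sequence of measures. Theorem \ref{thm:lsy}, applied conditionally on $V$, therefore yields
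\[
\E\,S_F(K_0(1-t);E,\rho(E))\to\int Fp_k.
\]

\subsubsection*{Step 2: Removing the GOE component}
Let $K=K_0(\theta)$ with $\theta\in[1-t,1]$, and let $x_i=N(\lambda_i(K)-E)$. By inclusion--exclusion, $S_F$ is a finite linear combination of unrestricted sums $\sum_{i_1,\ldots,i_j}\tilde F(x_{i_1},\ldots,x_{i_j})$ with $j\leq k$ and $\tilde F\in C_c^\infty(\R^j)$. Let $y=N^{-2k\delta}$, and let $\mathsf P_y(x)=y/(\pi(x^2+y^2))$. Convolving in one variable at a time gives
\[
\big|\tilde F*\mathsf P_y^{\otimes j}-\tilde F\big|(x)\leq Cy\prod_{l\leq j}(1+x_l^2)^{-1}.
\]
By \eqref{eq:monotone} averaged over a basis, or directly by the monotonicity of $\eta\im m_K$, Proposition \ref{prop:descent} gives $\sum_i(1+x_i^2)^{-1}=\im m_K(E+i/N)\prec N^\delta$. Up to an error $\prec N^{-k\delta}$, the unrestricted sum thus equals
\[
\int\tilde F(\xi)\prod_{l\leq j}\frac1\pi\im m_K\Big(E+\frac{\xi_l+iy}{N}\Big)\,d\xi.
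\]

We apply Lemma \ref{lem:comparison} to the product, with $Q=I/N$ and $\eta=y/N$. By Proposition \ref{prop:descent} and \eqref{eq:monotone}, we may take $\Lambda=N^{(5+2k)\delta}$, and then $\Phi\prec\Lambda^k$. Uniformly for $\xi$ in the support of $\tilde F$, the expectations at $\theta=1-t$ and $\theta=1$ differ by at most
\[
N^{\delta-c}\Lambda^{5+k}\,t/\eta+N^{-1}\leq N^{48k^2\delta-c}+N^{-1}=o(1).
\]
Hence $\E S_F(H;E,\rho(E))$ has the same limit as in Step 1.
\end{proof}

\subsection{Proofs of the applications}
In the first and third proofs, we truncate the underlying variables. The truncated matrix equals the original one with overwhelming probability, so this affects neither the global law nor the conclusions.

\begin{proof}[Proof of Corollary \ref{cor:tensor}]
We use Bombieri's inequality \cite{BBEM90}: symmetric tensors $B$ and $U$ of orders $j$ and $l$ satisfy
\[
\norm{\sym(B\otimes U)}_2^2\geq\binom{j+l}{j}^{-1}\norm{B}_2^2\norm{U}_2^2.
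\]
In particular, $1/(d-2)!\leq\norm{U}_2^2\leq1$. By the main theorem of \cite{AG23}, the spectral distribution of \eqref{eq:contraction} converges almost surely to the semicircle law along any subsequence on which $\norm{U}_2$ converges. The expected spectral distribution therefore converges along the full sequence.

Set to zero the entries of $\mathbf T$ that exceed $N^{1/4}$ in absolute value. This changes their variances by $o(1)$. Let $A=\E H$, let $\alpha$ range over the multisets of $d$ indices, and let $Z_\alpha$ be the centered contribution of the entry $\mathbf T(\alpha)$. It is supported on at most $d$ rows and columns, and $\norm{Z_\alpha}\leq CN^{-1/4}$. By independence, every tensor $S$ satisfies
\[
C^{-1}\norm{\sym S}_2^2\leq\Var\langle\mathbf T,S\rangle\leq C\norm{S}_2^2.
\]
The upper bound shows that every coordinate of $Hu$ has variance at most $C/N$ for a unit vector $u$. So $\norm{\E(H-\E H)^2}\leq C$, and \ref{cond:small} follows from Example \ref{eg:rank}. The lower bound with $S=B\otimes U$, together with Bombieri's inequality, gives \ref{cond:nondeg}.
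\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hypergraph}]
The matrix $A=\E H$ is a multiple of the all-ones matrix and has polynomially bounded norm. For an $r$-set $\alpha$, the summand is
\[
Z_\alpha=(Nc_2)^{-1/2}\xi_\alpha(\mathbf 1_\alpha\mathbf 1_\alpha^{\mathsf T}-I_\alpha).
\]
Here $\xi_\alpha$ is the standardized edge indicator, $\mathbf 1_\alpha$ is the indicator vector, and $I_\alpha$ is the coordinate projection. This matrix has rank at most $r$ and norm at most $CN^{-\varepsilon/2}$. Since $\E Z_\alpha^2\preceq(r-1)^2I_\alpha/(Nc_2)$, we have $\norm{\E(H-\E H)^2}\leq r$. This proves \ref{cond:small}.

Put $c_j=\binom{N-j}{r-j}$, with $c_j=0$ if $j>r$. Counting the $r$-sets that contain two given pairs gives
\[
\Var\Tr(HB)=\frac4N\Bigg[\beta_2^2\sum_{i<j}B(i,j)^2+\beta_1^2\sum_i\Big(\sum_{j\neq i}B(i,j)\Big)^2+\beta_0^2\Big(\sum_{i<j}B(i,j)\Big)^2\Bigg],
\]
where
\[
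\beta_2^2=\frac{c_2-2c_3+c_4}{c_2}\to1,\qquad\beta_1^2=\frac{c_3-c_4}{c_2}=O(N^{-1}),\qquad\beta_0^2=\frac{c_4}{c_2}=O(N^{-2})
\]
are nonnegative for large $N$. This proves \ref{cond:nondeg}. It also shows that the off-diagonal entries of $Z^{\mathrm g}$ can be written as $N^{-1/2}(\beta_2g_{ij}+\beta_1(g_i+g_j)+\beta_0g)$ with independent standard Gaussians. So $A+Z^{\mathrm g}$ differs from $\beta_2W$ by a matrix of bounded rank and a diagonal matrix of vanishing norm. By Remark \ref{rem:gaussian}, $\rho$ is the semicircle law.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:covariance}]
We may assume that $\varepsilon<1$. Put $\varepsilon'=\varepsilon/20$, and replace $x$ by $0$ whenever $\norm{x}_\infty>N^{\varepsilon'}$. The matrix $\Sigma=\E xx^{\mathsf T}$ is then diagonal, with $\Sigma\preceq I$ and $\norm{I-\Sigma}=O_D(N^{-D})$. Hence $A=\E H$ has vanishing norm. Decompose $Z_\alpha=(MN)^{-1/2}(x_\alpha x_\alpha^{\mathsf T}-\Sigma)$ using the direction of $x_\alpha$ and the standard basis. Then
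\[
\ell_T(Z_\alpha)\leq(MN)^{-1/2}\big(\norm{x_\alpha}_2\norm{Tx_\alpha}_2+\sqrt N\norm{T}_2\big).
\]
So \ref{cond:small} holds with $R=2N^{2\varepsilon'-\varepsilon/2}$ and $v=4N^{2\varepsilon'}$.

By sign invariance, the off-diagonal entries of $H$ are uncorrelated with each other and with the diagonal. Their variances are $s_{ij}/N$, where $s_{ij}=\E[x(i)^2x(j)^2]$ is bounded above and below. This proves \ref{cond:nondeg}. The moment bounds and the concentration of $\norm{x}_2$ give $\max_i|N^{-1}\sum_js_{ij}-1|\to0$. Thus $Z^{\mathrm g}$ is, up to a diagonal of vanishing norm, a Gaussian matrix with independent entries and an asymptotically stochastic variance profile. Wigner's moment calculation gives the semicircle law for it, and Remark \ref{rem:gaussian} applies.
\end{proof}

\section{Proofs of the technical results}\label{sec:technical}

\subsection{Proof of Lemma \ref{lem:comparison}}
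Write $K=K_a(\theta)$ and $f=\varphi\circ g$. Let $(Z'_\alpha)$ be an independent copy of $(Z_\alpha)$, including the decompositions, and put
\[
K^\alpha=K-\chi_\alpha Z_\alpha,\qquad K'=K^\alpha+\chi_\alpha Z'_\alpha.
\]
Then $K^\alpha$ is independent of $(\chi_\alpha,Z_\alpha,Z'_\alpha)$. The pairs $(K,Z'_\alpha)$ and $(K',Z_\alpha)$ have the same law.

\subsubsection*{Step 1: Cancelling the terms with two diamonds}
We differentiate the Bernoulli weights and use the heat equation for the Gaussian part. With $E_{ii}$ the diagonal matrix units, this gives
\begin{equation}\label{eq:derivative}
\frac{d}{d\theta}\E f(K)=\sum_\alpha\E\Big[f(K^\alpha+Z_\alpha)-f(K^\alpha)-\frac12\partial^2_{Z'_\alpha}f(K)\Big]-\frac{1}{2\kappa N}\sum_i\E\,\partial^2_{E_{ii}}f(K).
\end{equation}
Expand the bracket around $K^\alpha$. The first-order term has mean zero. The second-order terms cancel, since $\E\partial^2_{Z_\alpha}f(K^\alpha)=\E\partial^2_{Z'_\alpha}f(K^\alpha)$. So the $\alpha$-th term is at most $C\,\E S_\alpha$ in absolute value. Here $S_\alpha$ is the largest absolute value of a third derivative of $f$, in directions from $\{Z_\alpha,Z'_\alpha\}$, at a point $K^\alpha+sZ_\alpha$ with $s\in[0,1]$.

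\subsubsection*{Step 2: The exceptional event}
We may assume that $\varepsilon<c/10$. Put $\Lambda_1=N^{\varepsilon/6}\Lambda$. Let $\Omega_\alpha$ be the event that
\[
|e^{\mathsf T}G_{K^\alpha}(z_l)e'|\leq\Lambda_1
\]
for all $l$ and all $e,e'$ among the vectors of $Z_\alpha$, the vectors of $Z'_\alpha$, and an orthonormal eigenbasis of $Q$. The law of $K^\alpha$ is that of $K$ conditioned on $\chi_\alpha=0$, an event of probability $1-\theta$. By the hypothesis, polarization, and a union bound over $O(N^2)$ pairs,
\[
\mathbb P(\Omega_\alpha^c\mid Z_\alpha,Z'_\alpha)\leq\min\Big(1,\frac{N^{-D'}}{1-\theta}\Big)
\]
for any fixed $D'$ and large $N$. The integral of this bound over $\theta\in[0,1]$ is $O(N^{-D'}\log N)$.

Since $\norm{G}\leq N^2$, we always have $S_\alpha\leq N^C(\ell_I(Z_\alpha)+\ell_I(Z'_\alpha))^3$. By \ref{cond:small},
\[
\sum_\alpha\E\big(\ell_I(Z_\alpha)+\ell_I(Z'_\alpha)\big)^3\leq8RNv\leq8N.
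\]
For large $D'$, the events $\Omega_\alpha^c$ thus contribute $o(N^{-D})$ to the integral of \eqref{eq:derivative}, however many summands there are.

\subsubsection*{Step 3: Summing the terms with three diamonds}
On $\Omega_\alpha$, we also have $\norm{Q^{1/2}G_{K^\alpha}(z_l)e}_2\leq\Lambda_1$, because $\Tr Q=1$. So Lemma \ref{lem:cycle} applies at $K^\alpha$ with $X=Z_\alpha$ and $X'=Z'_\alpha$, for each $z_l$. Write $\ell_l$ and $L_l$ for the corresponding weights.

By \eqref{eq:derivatives}, $g$ varies by at most $C\Lambda_1^2R\leq N^{-c/2}$ over the points $K^\alpha+sZ_\alpha+s'Z'_\alpha$ with $s,s'\in[0,1]$. These points include $K$ and $K'$. The chain rule, \eqref{eq:derivatives}, and $L_l\leq2\Lambda_1R$ give
\[
S_\alpha\leq C\Lambda_1^4R\,\min\big(\Phi(g(K)),\Phi(g(K'))\big)\sum_lL_l^2.
\]

The weights $L_l$ involve the resolvent of $K^\alpha$, which depends on $\alpha$. To sum them, we return to a common resolvent. By \eqref{eq:weights},
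\[
\ell_l(Z'_\alpha;K)+\ell_l(Z_\alpha;K')\geq L_l-2\cdot L_l/4=L_l/2.
\]
Since $(K,Z'_\alpha)$ and $(K',Z_\alpha)$ have the same law,
\[
\E[S_\alpha\mathbf 1_{\Omega_\alpha}]\leq C\Lambda_1^4R\sum_l\E\big[\Phi(g(K))\,\ell_l(Z'_\alpha;K)^2\big].
\]
Now $K$ does not depend on $\alpha$ and is independent of $(Z'_\alpha)$. We apply \ref{cond:small} conditionally on $K$, with $T_l=Q^{1/2}G_K(z_l)$. The Ward identity gives $\norm{T_l}_2^2=\eta^{-1}\im g_l(K)$, and $|g_l(K)|\leq\Lambda_1$ with overwhelming probability. Therefore
\[
\sum_\alpha\E[S_\alpha\mathbf 1_{\Omega_\alpha}]\leq\frac{C\Lambda_1^5Rv}{\eta}\,\E\Phi(g(K))+o(N^{-D}).
\]

\subsubsection*{Step 4: The diagonal}
Let $\mathbf e_i$ be the standard basis. We have
\[
|\partial_{E_{ii}}g_l|\leq\norm{T_l\mathbf e_i}_2^2,\qquad|\partial^2_{E_{ii}}g_l|\leq2|G_K(z_l)(i,i)|\,\norm{T_l\mathbf e_i}_2^2.
\]
With overwhelming probability, $|G_K(z_l)(i,i)|$ and $\norm{T_l\mathbf e_i}_2$ are at most $\Lambda_1$ for all $i$ and $l$. On that event,
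\[
\sum_i|\partial^2_{E_{ii}}f(K)|\leq C\Phi(g(K))\Lambda_1^2\sum_l\norm{T_l}_2^2.
\]
So the last term of \eqref{eq:derivative} is at most $C\Lambda_1^3(N\eta)^{-1}\E\Phi(g(K))+o(N^{-D})$. Both $Rv$ and $N^{-1}$ are at most $N^{-c}$, and $C\Lambda_1^5\leq N^\varepsilon\Lambda^5$ for large $N$. Integrating \eqref{eq:derivative} proves the lemma. \qed

\subsection{Proof of Lemma \ref{lem:flow}}
Write $G_s$ and $m_s$ for the resolvent and Stieltjes transform of $V+B_s$, and put $\eta_*=N^{-1+\delta}$.

\subsubsection*{Step 1: One characteristic}
Fix $w$ with $\im w\geq\eta_*$. Let $z_s$ solve $\dot z_s=-m_s(z_s)$ with $z_0=w$. We stop at time $1$, or when $\eta_s=\im z_s$ reaches $\eta_*/2$. By It\^o's formula, $G=G_s(z_s)$ satisfies
\[
dG=-G\,dB_s\,G+N^{-1}G^3\,ds,\qquad d\eta_s=-\im m_s(z_s)\,ds.
\]
The martingale part of $m_s(z_s)$ has quadratic variation at rate
\[
2N^{-3}\norm{G^2}_2^2\leq2N^{-2}\eta_s^{-3}\im m_s(z_s).
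\]
Up to time $s$, this integrates to at most $(N\eta_s)^{-2}$. The drift is bounded by $N^{-1}\eta_s^{-2}\im m_s(z_s)$, which integrates to at most $(N\eta_s)^{-1}$. We apply the exponential martingale inequality up to the times when $\eta_s$ reaches each dyadic level. With overwhelming probability, for all $s$ before stopping,
\begin{equation}\label{eq:characteristic}
|m_s(z_s)-m_V(w)|\leq\frac{N^{\delta/4}}{N\eta_s}.
\end{equation}

Suppose also that $\im m_V(w)\geq\kappa_0/2$, and put $\Lambda=1+|u^{\mathsf T}G_V(w)u|$. Stop in addition when $|u^{\mathsf T}Gu|$ reaches $2\Lambda$ or when $\im m_s(z_s)$ falls to $\kappa_0/4$. Until then, $ds\leq-4\,d\eta_s/\kappa_0$. The martingale part of $u^{\mathsf T}Gu$ has quadratic variation at rate
\[
2N^{-1}\norm{Gu}_2^4\leq8\Lambda^2/(N\eta_s^2),
\]
and its drift is at most $2\Lambda/(N\eta_s^2)$. These integrate to at most $C\Lambda^2N^{-\delta}$ and $C\Lambda N^{-\delta}$ respectively. So $u^{\mathsf T}Gu$ changes by at most $\Lambda N^{-\delta/4}$ with overwhelming probability. Together with \eqref{eq:characteristic}, this shows that neither additional stopping rule is triggered. Thus, along the whole characteristic,
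\begin{equation}\label{eq:isotropic}
|u^{\mathsf T}G_s(z_s)u|\leq2\Lambda.
\end{equation}

\subsubsection*{Step 2: All characteristics}
By a union bound, the conclusions of Step 1 hold for all starting points in an $N^{-20}$-net of $\{|w|\leq2N,\ \im w\geq\eta_*\}$. Given $t$ and $z$, solve $\dot y_s=-m_s(y_s)$ backwards from $y_t=z$, and define $w_t(z)=y_0$. The imaginary part increases in backward time, so the solution exists, depends continuously on $z$, and satisfies (a).

Now let $t$ and $z$ be as in the lemma, and put $w=w_t(z)$. Let $z_s$ be the characteristic started at a net point $w'$ within $N^{-20}$ of $w$. By the Cauchy--Schwarz inequality,
\[
|m_s(y_s)-m_s(z_s)|\leq\frac{|y_s-z_s|}{2}\Big(\frac{\im m_s(y_s)}{\im y_s}+\frac{\im m_s(z_s)}{\im z_s}\Big).
\]
The expression in parentheses equals $-\frac{d}{ds}\log(\im y_s\im z_s)$. Hence, until $z_s$ is stopped,
\[
|y_s-z_s|\leq|w-w'|\Big(\frac{\im w\,\im w'}{\im y_s\,\im z_s}\Big)^{1/2}\leq N^{-17}.
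\]
Since $\im y_s\geq\eta_*$, the characteristic $z_s$ is not stopped before time $t$. The resolvents are $N^2$-Lipschitz in this region, so \eqref{eq:characteristic} gives
\[
|m_s(y_s)-m_V(w)|\leq\frac{N^{\delta/2}}{N\eta}\qquad(s\leq t).
\]
Taking $s=t$ proves the first part of (b), and $z-w=-\int_0^tm_s(y_s)\,ds$ proves the second. Finally, $\im m_V(w)\geq\kappa_0$ implies $\im m_V(w')\geq\kappa_0/2$, so (c) follows from \eqref{eq:isotropic}. \qed

\begin{thebibliography}{BBEM90}

\bibitem[ABB26]{ABB26} L. Avena, E. Bisi, and E. Bordiga, \emph{Semicircle laws with combined variance for non-uniform Erd\H{o}s--R\'enyi hypergraphs}, arXiv:2604.01877.

\bibitem[AEK19]{AEK19} O. Ajanki, L. Erd\H{o}s, and T. Kr\"uger, \emph{Stability of the matrix Dyson equation and random matrices with correlations}, Probab. Theory Related Fields \textbf{173} (2019).

\bibitem[AG23]{AG23} B. Au and J. Garza-Vargas, \emph{Spectral asymptotics for contracted tensor ensembles}, Electron. J. Probab. \textbf{28} (2023); arXiv:2110.01652.

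\bibitem[BBEM90]{BBEM90} B. Beauzamy, E. Bombieri, P. Enflo, and H. L. Montgomery, \emph{Products of polynomials in many variables}, J. Number Theory \textbf{36} (1990).

\bibitem[BI26]{BI26} R. Bonnin and A. Imbert, \emph{Spectral aspects of random heavy-tailed tensors}, arXiv:2607.24695.

\bibitem[Bia97]{Bia97} P. Biane, \emph{On the free convolution with a semi-circular distribution}, Indiana Univ. Math. J. \textbf{46} (1997).

\bibitem[BvH24]{BvH24} T. Brailovskaya and R. van Handel, \emph{Universality and sharp matrix concentration inequalities}, Geom. Funct. Anal. \textbf{34} (2024).

\bibitem[CES24]{CES24} G. Cipolloni, L. Erd\H{o}s, and D. Schr\"oder, \emph{Mesoscopic central limit theorem for non-Hermitian random matrices}, Probab. Theory Related Fields \textbf{188} (2024).

\bibitem[Che17]{Che17} Z. Che, \emph{Universality of random matrices with correlated entries}, Electron. J. Probab. \textbf{22} (2017).

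\bibitem[EHR25]{EHR25} L. Erd\H{o}s, J. Henheik, and V. Riabov, \emph{Cusp universality for correlated random matrices}, Comm. Math. Phys. (2025).

\bibitem[EKS19]{EKS19} L. Erd\H{o}s, T. Kr\"uger, and D. Schr\"oder, \emph{Random matrices with slow correlation decay}, Forum Math. Sigma \textbf{7} (2019).

\bibitem[ESY11]{ESY11} L. Erd\H{o}s, B. Schlein, and H.-T. Yau, \emph{Universality of random matrices and local relaxation flow}, Invent. Math. \textbf{185} (2011).

\bibitem[EY17]{EY17} L. Erd\H{o}s and H.-T. Yau, \emph{A dynamical approach to random matrix theory}, Courant Lecture Notes, vol. 28, Amer. Math. Soc., 2017.

\bibitem[GCC22]{GCC22} J. H. de Morais Goulart, R. Couillet, and P. Comon, \emph{A random matrix perspective on random tensors}, J. Mach. Learn. Res. \textbf{23} (2022).

\bibitem[HLY15]{HLY15} J. Huang, B. Landon, and H.-T. Yau, \emph{Bulk universality of sparse random matrices}, J. Math. Phys. \textbf{56} (2015).

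\bibitem[Kla07]{Kla07} B. Klartag, \emph{A central limit theorem for convex sets}, Invent. Math. \textbf{168} (2007).

\bibitem[KY17]{KY17} A. Knowles and J. Yin, \emph{Anisotropic local laws for random matrices}, Probab. Theory Related Fields \textbf{169} (2017).

\bibitem[LP12]{LP12} L. Lu and X. Peng, \emph{Loose Laplacian spectra of random hypergraphs}, Random Structures Algorithms \textbf{41} (2012).

\bibitem[LSY19]{LSY19} B. Landon, P. Sosoe, and H.-T. Yau, \emph{Fixed energy universality of Dyson Brownian motion}, Adv. Math. \textbf{346} (2019).

\bibitem[Meh04]{Meh04} M. L. Mehta, \emph{Random matrices}, 3rd ed., Elsevier, 2004.

\bibitem[MPT24]{MPT24} S. S. Mukherjee, D. Pal, and H. Talukdar, \emph{Spectra of adjacency and Laplacian matrices of Erd\H{o}s--R\'enyi hypergraphs}, preprint, 2024.

\bibitem[MT24]{MT24} S. S. Mukherjee and H. Talukdar, \emph{Spectra of contractions of the Gaussian orthogonal tensor ensemble}, preprint, 2024.

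\bibitem[TV11]{TV11} T. Tao and V. Vu, \emph{Random matrices: universality of local eigenvalue statistics}, Acta Math. \textbf{206} (2011).

\bibitem[vSW19]{vSW19} P. von Soosten and S. Warzel, \emph{Random characteristics for Wigner matrices}, Electron. Commun. Probab. \textbf{24} (2019).

\end{thebibliography}

\end{document}
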